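\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Finiteness of Picard jumps]{Finiteness of Picard Jumps in Monomial Deformations and in Pencils of Cyclic Covers}
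\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Zilber--Pink conjecture predicts that a pencil of surfaces with big monodromy and large geometric genus has only finitely many members with extra divisors. We prove this, with no bound on the degree or the height of the parameter, for pencils with enough diagonal symmetry. The result applies to the cyclic covers of prime degree $d\geq 11$ branched along any Lefschetz pencil of plane curves of degree $d$. It also applies, in every even dimension, to monomial deformations of Fermat hypersurfaces of large prime degree. If the monomial omits exactly one variable, then all but finitely many members have no primitive Tate class.
\end{abstract}

\maketitle

\section{Introduction}

Fix an odd integer $n=2k+1\geq 3$, a prime number $d$, and a vector $\bb=(b_0,\dots,b_n)$ of nonnegative integers with sum $d$. We are interested in the algebraic cycles on the members of the pencil
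\begin{gather*}
X_\lambda\colon\ \sum_{i=0}^n x_i^d+\lambda\prod_{i=0}^n x_i^{b_i}=0 .
\end{gather*}
Let $G_{\max}\subset\mu_d^{n+1}/\mu_d$ be the subgroup fixing the deforming monomial. Extending work of Doran, Kelly, Salerno, Sperber, Voight and Whitcher \cite{DKSSVW}, Kloosterman \cite{Kl17} showed that the $G_{\max}$-invariant cohomology of such a pencil gives a common factor of the zeta functions of the Delsarte pencils that it covers. He also studied the generic Picard groups of ten quartic pencils. The next question is which members have more cycles than the generic one.

For the quartic pencils these members are dense. In larger degree an extra divisor class imposes several conditions on a single parameter, and one expects the opposite.

\begin{Conjecture}[de Jong, see {\cite[Section~3]{BKU}}]\label{conjDJ}
A Lefschetz pencil of surfaces of degree at least $5$ in $\PP^3$ has only finitely many smooth members of Picard number greater than one.
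\end{Conjecture}

This statement and its analogues for other pencils are zero-dimensional cases of the Zilber--Pink conjecture for variations of Hodge structure. Baldi, Klingler and Ullmo \cite{BKU} control the atypical loci of positive dimension, but not the isolated points. Cadoret and Tamagawa \cite{CaTa} proved finiteness for parameters of bounded degree, and Maulik and Poonen \cite{MP} proved that the jumping locus is $p$-adically nowhere dense. For curves in $Y(1)^3$ and in $\mathcal{A}_2$, proofs of the Zilber--Pink conjecture have recently appeared \cite{Papas,OAI}. These concern families of abelian varieties.

We prove unconditional finiteness for two classes of pencils with symmetry. A \emph{Tate class} on a variety $X$ of dimension $2k$ over a finitely generated field $K$ is an element of $H^{2k}(X_{\overline K},\Q_p(k))$ fixed by an open subgroup of the Galois group. Classes of algebraic cycles are Tate classes for every $p$.

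\begin{Theorem}\label{thmMon}
There is a constant $d_0(n)$ with the following property. Suppose that $d\geq d_0(n)$ and that at most one $b_i$ is zero. Let $p$ be a sufficiently large prime which is a primitive root modulo~$d$.
\begin{enumerate}
\item For all but finitely many $\lambda\in\overline\Q$, every primitive Tate class on $X_\lambda$ is $G_{\max}$-invariant.
\item Suppose that one $b_i$ is zero. Then for all but finitely many $\lambda\in\overline\Q$ there is no nonzero primitive Tate class on $X_\lambda$, so the Tate conjecture with $\Q_p$-coefficients holds for $X_\lambda$. For all but finitely many $\lambda\in\C$, every algebraic class in $H^{2k}(X_\lambda,\Q)$ is a multiple of the class of a linear section.
\end{enumerate}
\end{Theorem}

For instance, for every large prime $d$ the surface $x_0^d+x_1^d+x_2^d+x_3^d+\lambda x_0^{d-2}x_1x_2=0$ has Picard number one for all but finitely many complex $\lambda$. The second result is the analogue of Conjecture~\ref{conjDJ} for cyclic covers of the plane. It holds for every Lefschetz pencil, whatever its field of definition.

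\begin{Theorem}\label{thmCyc}
Let $d\geq 11$ be prime and let $f_0+tf_1$ be a Lefschetz pencil of complex plane curves of degree $d$. Then for all but finitely many $t\in\C$ the Picard group of the surface
\begin{gather*} x_3^d=f_0(x_0,x_1,x_2)+tf_1(x_0,x_1,x_2)\end{gather*}
is generated by the hyperplane class.
\end{Theorem}

We do not prove Conjecture~\ref{conjDJ} itself, and we do not prove finiteness for the invariant classes in Theorem~\ref{thmMon}. In the absence of symmetry the method gives the following.

\begin{Theorem}\label{thmLoc}
Let $Y_t$ be a Lefschetz pencil of surfaces of degree at least $5$ in $\PP^3$ over a number field $K$. There is an integer $m$ such that the following holds for every sufficiently large prime $p$. With finitely many exceptions, if $t\in\overline K$ and $Y_t$ has Picard number greater than one, then every completion of $K(t)$ above $p$ has degree less than $m$ over $\Q_p$. In particular, only finitely many such $t$ are roots of unity.
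\end{Theorem}

The same statement holds for the invariant classes on $X_\lambda$, see Remark~\ref{rmkInv}.

The proofs take place at a single prime $p$. A Tate class at $t$ gives a horizontal section of de Rham cohomology on the residue disc of $t$, whose value at $t$ lies in $F^k$. Transporting this section by Frobenius gives one such condition at each Galois conjugate of $t$. As long as the conjugates stay within a fixed distance less than $1$ of the Frobenius iterates of $t$, these conditions define a closed subset of an affinoid. This subset has finitely many components, and the Ax--Schanuel theorem shows that they contain only finitely many of our points.

The main difficulty comes from highly ramified $t$, which lie near the boundary of their residue discs. We show in Proposition~\ref{prpCluster} that such a point has many conjugates close to itself. This requires no assumption on the Newton polygon or on the reduction type of the fibre.

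The combination of a semilinear Frobenius with Ax--Schanuel is due to Lawrence and Venkatesh \cite{LV}, who use it for points over a fixed number field. The separate treatment of Frobenius and inertia conjugates follows the $p$-adic approach to torsion points, see \cite{Buium,Scanlon} and, for Zilber--Pink in abelian varieties, \cite{DP}. The estimates behind Proposition~\ref{prpCluster} are inspired by Dwork's theory of logarithmic growth \cite{Dwork,ChTs}.

Section~\ref{secGen} contains a finiteness criterion for general one-parameter families. We apply it to monomial deformations in Section~\ref{secMon} and to Lefschetz pencils in Section~\ref{secLef}. Appendix~\ref{appFer} contains an estimate for the Hodge numbers of Fermat hypersurfaces.

\section{Tate classes in one-parameter families}\label{secGen}

Fix a finitely generated field $K$ of characteristic zero, a smooth geometrically connected curve $S$ over $K$, and a polarized smooth projective family $\mathcal X\to S$ of relative dimension $2k>0$. Let a group $G\cong\mu_d^l$, possibly trivial, act on the fibres and preserve the polarization.

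The primitive part of the relative de Rham cohomology in degree $2k$ is a direct sum $\bigoplus_\chi H_\chi$, indexed by the characters of $G$. We write characters additively. We call $H_\chi$ a \emph{piece}, and we call the $H_{u\chi}$ with $u\in\F_d^*$ its \emph{conjugates}. Put
\begin{gather*} a(\chi):=\rk H_\chi/F^kH_\chi .\end{gather*}
After an embedding $K\to\C$ each piece is a complex variation of Hodge structure. The local systems of conjugate pieces differ by an automorphism of the coefficient field $\C$. The sum of the conjugates of $H_\chi$ corresponds to a direct summand of the $\Q_p$-cohomology. Let $\Sigma_p(\chi)\subset S(\overline K)$ be the set of points where this summand contains a nonzero Tate class.

\begin{Definition}
A piece of rank $r$ has \emph{big monodromy} if $r\geq5$ and the identity component of the Zariski closure of its monodromy group is $\mathrm{SL}_r$, $\mathrm{SO}_r$ or $\mathrm{Sp}_r$, in the standard representation.
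\end{Definition}

For a local system $V$ we write $\g(V)\subset\mathrm{End}(V)$ for the local system formed by the Lie algebras of the Zariski closures of the monodromy groups.

\begin{Definition}
Let $V$ and $V'$ be local systems on complex curves $S$ and $S'$. A \emph{link} is an irreducible curve $Z\subset S\times S'$, dominating both factors, such that $\g(V)$ and $\g(V')$ become isomorphic as local systems of Lie algebras on a finite cover of a dense open subset of $Z$. Two nonconstant points with values in an extension field of $\C$ are \emph{linked} if their pair lies on a link. We call $V$ and $V'$ \emph{commensurable} if a link exists.
\end{Definition}

Both notions are equivalence relations. Two pieces over $K$ are called commensurable if they become so for some pair of embeddings $K\to\C$.

\begin{Theorem}\label{thmGen}
Suppose that $H_\chi$ has rank $r$ and big monodromy.
\begin{enumerate}
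\item Let $\chi\neq0$. Suppose that there is a set $I$ of pairwise noncommensurable conjugates with
\begin{gather}\label{eqnCrit} \sum_{\chi'\in I}\big(a(\chi')-2\big)\geq r .\end{gather}
Then $\Sigma_p(\chi)$ is finite for every sufficiently large prime $p$ which is a primitive root modulo~$d$.
\item Let $\chi=0$, let $a(\chi)\geq3$ and let $K$ be a number field. There is an integer $m$ such that, for every sufficiently large prime $p$ and all but finitely many $t\in\Sigma_p(\chi)$, all completions of $K(t)$ above $p$ have degree less than $m$ over $\Q_p$.
\end{enumerate}
\end{Theorem}

\subsection{Links and Ax--Schanuel}
In this subsection we work over $\C$, and all pieces have big monodromy. Their Lie algebras are then simple and different from $\mathfrak{sl}_2$.

\begin{Lemma}\label{lemUnique}
The isomorphism in the definition of a link is unique, so it is defined on a dense open subset of the link itself. It respects the Hodge filtrations.
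\end{Lemma}

\begin{proof}
The local system $\g(V)$ stays irreducible on finite covers. By Schur's lemma it has no nontrivial Lie algebra automorphism. Moreover, the structure of a polarizable complex variation of Hodge structure on an irreducible local system is unique up to a shift \cite[Proposition~1.13]{De87}. The shift is zero, because the Hodge numbers of $\g(V)$ and $\g(V')$ are symmetric about zero.
\end{proof}

\begin{Lemma}\label{lemLinks}
There are only finitely many links between a piece $V$ and itself.
\end{Lemma}

\begin{proof}
Conjugate pieces have the same links with themselves. Some conjugate has a nonconstant period map, since the monodromy is infinite, so we may assume that $V$ does. Fix a Lie algebra $\g$ isomorphic to the fibres of $\g(V)$. The Hodge filtration gives a period map $\mathcal P$ from the universal cover of $S$ to a flag variety $\mathrm{Fl}$ which is homogeneous under $\Aut(\g)$.

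The $N$-jet of $\mathcal P$ at $t\in S$ depends algebraically on $t$, on an isomorphism $\g(V)_t\cong\g$, and on the jet of a local coordinate at $t$. So $t$ determines an orbit $O_N(t)$ of $N$-jets under $\Aut(\g)$ and coordinate changes. The relation $O_N(t)=O_N(t')$ is a constructible equivalence relation on $S$. By Lemma~\ref{lemUnique}, its closure in $S\times S$ contains every link.

Suppose that there are infinitely many links. Then for each $N$ this relation is dense, so it has a cofinite equivalence class. Choose $t$ in all these classes with $\mathcal P'(t)\neq0$, and a local coordinate $z$ at $t$. For small $c$ the jet of $\mathcal P(c+z)$ lies in $O_N(t)$. Differentiating at $c=0$ gives
\begin{gather*} \mathcal P'(z)\equiv X\cdot\mathcal P(z)+y(z)\mathcal P'(z)\bmod z^{N+1},\qquad X\in\g,\quad y(0)=0 .\end{gather*}
Thus $X$ is nonzero and tangent to $\mathcal P$ to order $N$. The elements of $\g$ tangent to order $N$ form a decreasing sequence of vector spaces. So some nonzero $X$ is tangent to all orders, and hence along the whole universal cover. The space of such $X$ is invariant under monodromy, so it equals $\g$. Then $\dim\mathrm{Fl}=1$, which forces $\g=\mathfrak{sl}_2$, a contradiction.
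\end{proof}

We use the Ax--Schanuel theorem of \cite[Theorem~A]{BCFN} in the following form. Consider a flat algebraic bundle with regular singularities on a smooth variety $Z$, whose connected algebraic monodromy group $\Gamma$ is semisimple. Let $g$ be its fundamental matrix along a nonconstant Zariski dense formal arc. Then
\begin{gather}\label{eqnAS} \trdeg_\C\C(Z)(g)\geq\dim\Gamma+1 .\end{gather}
(Apply the cited theorem to the Zariski closure of the lifted arc in the principal bundle, and to a branch of its intersection with the leaf which contains the arc.)

\begin{Proposition}\label{prpAS}
For $i$ in a finite set $I$, let $V_i$ be a piece on a curve $S_i$, and put $a_i=\rk V_i/F^k$. Let $t_i\in S_i(\C[[\xi]])$ be nonconstant arcs, no two of which are linked. Let $E$ be a vector space of dimension at most $r$, and let $\alpha_i$ be an injective linear map from $E$ to the horizontal sections of $t_i^*V_i$. If some nonzero $v\in E\otimes\C[[\xi]]$ satisfies $\alpha_i(v)\in F^k$ for all $i$, then $\sum_i(a_i-2)<r$.
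\end{Proposition}

\begin{proof}
Let $Z$ be a resolution of the Zariski closure of the arc $(t_i)$ in $\prod S_i$. The arc lifts to $Z$. Let $\Gamma_i$ be the connected monodromy group of $V_i$. The monodromy Lie algebra of $\bigoplus V_i$ on $Z$ surjects onto each $\mathrm{Lie}\,\Gamma_i$. It also surjects onto the sum of any two of them. Otherwise its image would be the graph of an isomorphism, and the image of $Z$ in $S_i\times S_j$ would be a link. By the Goursat--Ribet lemma, $\Gamma=\prod\Gamma_i$.

In algebraic frames we have $\alpha_i(v)=g_iT_iv$, where $g_i$ is a fundamental matrix and $T_i$ is a constant injective matrix. Let $\Omega$ be the algebraic closure of the field generated by $\C(Z)$ and the ratios of the coordinates of $v$. Then $\trdeg_\C\Omega\leq|I|+r-1$.

The matrix $g_i$ lies on a $\Gamma_i$-torsor defined over $\Omega$. The $\Gamma_i$-orbit of a nonzero vector has codimension at most one in the standard representation. So the condition $g_iT_iv\in F^k$ defines a subvariety of the torsor of codimension at least $a_i-1$. Hence
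\begin{gather*}\trdeg_\C\C(Z)(g_i\colon i\in I)\leq|I|+r-1+\dim\Gamma-\sum_i(a_i-1).\end{gather*}
Comparison with \eqref{eqnAS} finishes the proof.
\end{proof}

\subsection{Horizontal sections}
To prove Theorem~\ref{thmGen} we may enlarge $K$ and replace $S$ by a finite cover. By \cite{KKMS} we may then assume that the family extends to a projective semistable family over the compactification $\overline S$. We call the points of $\overline S\setminus S$ \emph{cusps}. The logarithmic de Rham cohomology is Deligne's canonical extension, so the pieces extend to filtered direct summands of it. Cover $\overline S$ by finitely many affine charts $U$, each with an \'etale function $z$ whose zeros are exactly the cusps in $U$, and with bases of the pieces adapted to $F^\bullet$.

Spread these data out over a smooth $\Z$-algebra with fraction field $K$, so that the Hodge cohomology is locally free. For each large prime $p$, embed this algebra in the ring of integers of a finite unramified extension of $\Q_p$. Such an embedding is obtained by lifting a closed point very generally. If $K$ is a number field we can use any place above $p$. From now on \emph{we regard $\overline S$ as a curve over $\Z_p$}. It may have several geometric components, and an isomorphism $\C_p\cong\C$ identifies each of them with the base change of the original curve along an embedding $K\to\C$. Let $\Sigma\subset S(\overline\Q_p)$ be the set of points where our summand contains a nonzero class fixed by an open subgroup of the local Galois group. It suffices to prove the assertions of the theorem for $\Sigma$.

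Let $\widehat U=\mathrm{Spf}\,A$ be the $p$-adic completion of a chart, and let $\varphi$ be the lift of Frobenius with $\varphi^*z=z^p$. Logarithmic crystalline cohomology \cite{HK} gives horizontal maps
\begin{gather*}\Phi\colon\ \varphi^*H_\chi\to H_{p\chi},\end{gather*}
which are isomorphisms after inverting $p$. For large $p$ we have strong divisibility \cite[Theorem~6.2]{Fa}: the map $\Phi$ is divisible by $p^i$ on $\varphi^*F^i$, and the images of the maps $p^{-i}\Phi$ generate $H_{p\chi}$.

Put $W=W(\overline\F_p)$ and $K_0=W[1/p]$, and normalize $|p|=1/p$. Let $\sigma$ be a continuous automorphism of $\C_p$ which induces Frobenius on $K_0$. For $x\in U(\overline\F_p)$ let $D_x$ be its residue disc, and let $[x]\in D_x$ be the point where $z$ takes a Teichm\"uller value. Both $\varphi$ and $\sigma$ map $D_x$ to $D_{\sigma x}$. We measure distances in $D_x$ with $z$, and we write $D(t,s)$ for a closed disc of radius $s$. Put
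\begin{gather*}\rho(t):=|z(t)-z([x])|<1\qquad(t\in D_x).\end{gather*}

We recall two forms of Dwork's trick. First, every vector in the fibre at $[x]$ which is killed by the residue of the connection extends uniquely to a horizontal section on $D_x$. (The residue is zero unless $x$ is a cusp.) Second, consider parallel transport from $t$ to the point of its residue disc with coordinate $z(t)(1+w)$. It is analytic on $\widehat U^{\rm rig}\times\{|w|\leq s\}$ for every $s<1$. Indeed, it converges for $|w|\leq|p|$, and $\Phi$ enlarges the radius.

\begin{Lemma}\label{lemSection}
Let $t\in\Sigma\cap D_x$. The sum of the conjugates of $H_\chi$ has a nonzero horizontal section $\gamma$ on $D_x$, defined over $K_0$, such that
\begin{gather*}\Phi\varphi^*\gamma^\sigma=p^k\gamma\qquad\text{and}\qquad\gamma(t)\in F^k .\end{gather*}
\end{Lemma}

\begin{proof}
Choose a finite extension $L$ of $K_0$, with uniformizer $\pi$, over which $t$ and the Tate class are defined. Choose $g\colon\mathrm{Spf}\,W[[\xi]]\to\widehat U$ with $g(0)=[x]$ and $g(\pi)=t$. If $x$ is a cusp, we take $g^*z$ to be a power of $\xi$ times a unit. The pulled back family is log smooth of Cartier type for the log structure given by $\xi$.

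By base change, the Hyodo--Kato cohomology of $\mathcal X_t$ is the fibre at $[x]$ of the logarithmic de Rham cohomology. Its monodromy operator is a nonzero multiple of the residue, and on the kernel of the residue its Frobenius is $\Phi\sigma$. The Hyodo--Kato isomorphism is obtained from the unique Frobenius equivariant section over the divided power envelope of $W[[\xi]]\to\mathcal O_L$, by evaluating at $\pi$. On the kernel of the residue this section is horizontal. So there the isomorphism is $\gamma([x])\mapsto\gamma(t)$, with $\gamma$ horizontal on $D_x$.

We now apply the semistable comparison theorem (\cite{Tsuji}; see \cite[Theorem~9.5]{CK} for local equations $y_1\cdots y_e=\pi^c$). It attaches to the Tate class a nonzero element of the kernel of monodromy, with Frobenius eigenvalue $p^k$, whose image in de Rham cohomology lies in $F^k$. By functoriality this image lies in the sum of the conjugates of $H_\chi$.
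\end{proof}

Assume from now on that $\chi=0$ or that $p$ is a primitive root modulo $d$. The conjugates of $\chi$ are then the characters $\chi_j:=p^{-j}\chi$ for $0\leq j<f$, where $f=1$ or $f=d-1$. Let $\gamma_j$ be the image under $\sigma^j$ of the $\chi_j$-component of $\gamma$. It is a horizontal section of $H_{\chi_j}$ on $D_{\sigma^jx}$, and for $j\geq0$
\begin{gather}\label{eqnGamma}
\Phi\varphi^*\gamma_{j+1}=p^k\gamma_j,\qquad\gamma_f=\gamma_0^{\sigma^f},\qquad\gamma_j(\tau t)\in F^k .
\end{gather}
Here $\tau$ is any continuous automorphism of $\C_p$ which agrees with $\sigma^j$ on $K_0$.

\begin{Remark}\label{rmkEmpty}
By \eqref{eqnGamma} all $\gamma_j$ are nonzero. So $\Sigma$ is empty if $F^k$ vanishes on some conjugate of $H_\chi$. This uses no assumption on the monodromy.
\end{Remark}

\subsection{Points near the boundary of a residue disc}
Replace $\chi$ by a conjugate with $a(\chi)\geq3$. Our aim is the following.

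\begin{Proposition}\label{prpCluster}
For every integer $m$ there are $s<1$ and $\rho_0<1$ such that every $t\in\Sigma\cap\widehat U^{\rm rig}$ with $\rho(t)>\rho_0$ has at least $m$ distinct conjugates over $K_0$ in $D(t,s)$.
\end{Proposition}

Let $\nu_j\geq0$ be the largest integer with $F^{\nu_j}H_{\chi_j}=H_{\chi_j}$. Put $M=\bigoplus_{j<f}H_{\chi_j}$, and let $q$ be the projection of $M$ onto $M/\bigoplus F^{\nu_j+1}H_{\chi_j}$. In our bases $q$ is a coordinate projection. Let $\Psi\colon\varphi^*M\to M$ be given by $p^{-\nu_j}\Phi$ on $\varphi^*H_{\chi_j}$. It is a matrix over $A$, and by strong divisibility $\Psi$ and $q$ have the same kernel modulo $p$. Put
\begin{gather*}N=\rk M,\qquad\partial=z\frac{d}{dz},\qquad\Psi_i=\Psi\cdot\varphi^*\Psi\cdots(\varphi^{i-1})^*\Psi .\end{gather*}

\begin{Lemma}\label{lemMatrices}
If $p$ is large, there are matrices $R_i$, $R'$, $R''$ over $A$ and an element $h\in zA$, nonzero modulo $p$ on every component, such that
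\begin{align}
h\,\delta&=\textstyle\sum_{i=0}^N R_i\,\partial^i(q\delta)\quad\text{for every horizontal section $\delta$ of $M$},\label{eqnA}\\
h\,q&\equiv R'\Psi\bmod p,\label{eqnB}\\
h\,(\varphi^N)^*\Psi_N&\equiv R''q\Psi_{2N}\bmod p.\label{eqnC}
\end{align}
\end{Lemma}

\begin{proof}
Each piece is irreducible. So the coordinates of $q$ and their first $N$ covariant derivatives span the dual of $M$ at the generic point. This gives \eqref{eqnA} over $K$, and hence over $A$ for large $p$.

For the two congruences we work over the function field of a component of $U$ modulo $p$. It suffices to compare kernels and then clear denominators. This proves \eqref{eqnB}. The images of the $\Psi_i$ decrease, so they are equal to a fixed subspace $M_\infty$ for $i\geq N$. Then $\Psi$ maps $\varphi^*M_\infty$ isomorphically onto $M_\infty$. Since $\Psi$ and $q$ have the same kernel, $q$ is injective on $M_\infty$. Hence $q\Psi_{2N}=q\Psi_N\cdot(\varphi^N)^*\Psi_N$ has the same kernel as $(\varphi^N)^*\Psi_N$. This proves \eqref{eqnC}.
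\end{proof}

Put $\delta_j=p^{e_j}\gamma_j$, where $e_0=0$ and $e_{j+1}=e_j+\nu_{j+1}-k$. Then \eqref{eqnGamma} gives
\begin{gather}\label{eqnDelta}
\delta_j=\Psi\varphi^*\delta_{j+1},\qquad\delta_f=p^{e_f}\delta_0^{\sigma^f},\quad e_f\geq-fk,\qquad q\delta_0(t)=0 .
\end{gather}
The last equality holds because $a(\chi)>0$ implies $k>\nu_0$. We write $\|\cdot\|$ for the maximum norm and $\|\cdot\|_D$ for the supremum norm on a disc $D$. Fix $\eta<1$ with $\eta^{3N+1}>|p|$.

\begin{Lemma}\label{lemGrowth}
For every $C>0$ there are $s<\rho_0<1$ such that, if $t\in\Sigma\cap\widehat U^{\rm rig}$ and $\rho(t)>\rho_0$, then
\begin{gather*}\|\delta_0\|_{D(t,s)}\geq C\,\|\delta_0\|_{D(t,|p|)} .\end{gather*}
\end{Lemma}

\begin{proof}
Let $J$ be a large integer, and choose $s_1<1$ with $s_1^N\geq\eta$. For $0\leq j\leq JN$ let $D_j$ be the disc about $\varphi^jt$ of radius $s_1^{p^{j-JN}}$. Then $\varphi(D_j)=D_{j+1}$. We take for $s$ the radius of $D_0$.

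The orders of vanishing of $h$ modulo $p$ are bounded, say by $c$. So $|h(t')|\geq\rho(t')^c$ whenever $\rho(t')^c>|p|$, uniformly in the residue disc. Also $\rho(\varphi t')=\rho(t')^p$ if $\rho(t')$ is close to $1$. Hence we can choose $\rho_0$ so that $|h|\geq\eta$ on all the $D_j$.

We first compare the values at the centres. Put $n_i=\|\delta_{iN}(\varphi^{iN}t)\|$, so that $0<n_0\leq n_1$. Evaluate \eqref{eqnC} at $\varphi^{iN}t$ and apply it to the value of $\delta_{(i+2)N}$ at $\varphi^{(i+2)N}t$. This gives
\begin{gather*}\eta\,n_{i+1}\leq\max\big(\|q\delta_{iN}(\varphi^{iN}t)\|,\ |p|\,n_{i+2}\big).\end{gather*}
Let $\kappa=\eta/|p|$. Since $q\delta_0(t)=0$ we get $n_2\geq\kappa n_1$. If $n_{i+1}\geq\kappa n_i$, then $\eta n_{i+1}>n_i$, and the inequality gives $n_{i+2}\geq\kappa n_{i+1}$. By induction $n_J\geq\kappa^{J-1}n_0$.

Next we compare the norms on the discs. By \eqref{eqnA} and Cauchy's inequality,
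\begin{gather*}\|q\delta_{j+1}\|_{D_{j+1}}\geq\eta s_1^N\|\delta_{j+1}\|_{D_{j+1}}\geq\eta^2\|\delta_{j+1}\|_{D_{j+1}} .\end{gather*}
Applying \eqref{eqnB} to $\varphi^*\delta_{j+1}$ on $D_j$, we find
\begin{gather*}\eta^3\|\delta_{j+1}\|_{D_{j+1}}\leq\max\big(\|\delta_j\|_{D_j},\ |p|\,\|\delta_{j+1}\|_{D_{j+1}}\big).\end{gather*}
As $\eta^3>|p|$, this means that $\|\delta_j\|_{D_j}\geq\eta^3\|\delta_{j+1}\|_{D_{j+1}}$. Altogether
\begin{gather*}\|\delta_0\|_{D_0}\geq\eta^{3NJ}n_J\geq\kappa^{-1}\big(\eta^{3N}\kappa\big)^Jn_0 .\end{gather*}
Since $\eta^{3N}\kappa>1$, this exceeds $Cn_0$ for large $J$.

Finally, the $i$-th Taylor coefficient of $\delta_0$ at $t$ has norm at most $n_0/|i!\,z(t)^i|$. We have $|z(t)|\geq|h(t)|>|p|^{1/2}$ and $|i!|\geq|p|^{i/2}$. So $\|\delta_0\|_{D(t,|p|)}=n_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prpCluster}]
Apply Lemma~\ref{lemGrowth} with $C=p^{2fkm}$. Write $\rho=\rho(t)=p^{-v}$ and $D=D([x],\rho)$. The residue field of $W$ is infinite. So some $W$-linear combination $y$ of the coordinates of $\delta_0$ has the same norm as $\delta_0$ on both $D(t,s)$ and $D$. We count the zeros of $y$ with multiplicity.

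If $y$ has $Z_1$ zeros in $D(t,s)$, then $\|y\|_{D(t,s)}\leq p^{Z_1}\|y\|_{D(t,|p|)}$. Hence $Z_1\geq2fkm$.

Let $Z_2$ be the number of zeros in $D$, and put $D'=D([x],\rho^{1/p^f})$. Then $\varphi^f(D')\subset\sigma^f(D)$, so \eqref{eqnDelta} gives
\begin{gather*}p^{Z_2v(1-p^{-f})}\|y\|_D\leq\|y\|_{D'}\leq\|\delta_0\|_{D'}\leq\|\delta_f\|_{\sigma^f(D)}\leq p^{fk}\|y\|_D .\end{gather*}
Hence $Z_2\leq2fk/v$.

The function $y$ is defined over $K_0$. So each conjugate of the disc $D(t,s)$ over $K_0$ contains $Z_1$ zeros of $y$. These discs lie in $D$ and are equal or disjoint, so there are at most $Z_2/Z_1\leq1/(mv)$ of them. On the other hand, $K_0(t)$ contains an element of valuation $v$, so $t$ has at least $1/v$ conjugates. They are distributed equally among the conjugate discs. Thus each disc contains at least $m$ of them.
\end{proof}

\subsection{Proof of Theorem~\ref{thmGen}}
By Lemma~\ref{lemLinks} there is an integer $B$ such that, for the piece $H_\chi$, every nonconstant point is linked to at most $B$ points, counted on all geometric components. If $K$ is a number field then $B$ can be chosen independently of $p$. Put $m=Br$.

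Suppose that the theorem fails. Then there is an infinite sequence of distinct points $t\in\Sigma$, which in case (2) have degree at least $m$ over $\Q_p$. We pass to subsequences freely. We may assume that all $t$ lie in one $\widehat U^{\rm rig}$, and that $\rho(t)$ either tends to $1$ or is bounded away from $1$. To each $t$ we attach a tuple of conjugates $t_i=\tau_it$, where $\tau_i$ agrees with $\sigma^{j_i}$ on $K_0$ and the integers $j_i$ do not depend on $t$.
\begin{enumerate}
\item[(a)] If $\rho(t)\to1$, we take $m$ distinct conjugates as in Proposition~\ref{prpCluster}, with all $j_i=0$.
\item[(b)] If $\rho(t)$ is bounded away from $1$ and we are in case (1), we take $t_i=\sigma^{j_i}t$, where $\chi_{j_i}$ runs through $I$.
\item[(c)] If $\rho(t)$ is bounded away from $1$ and we are in case (2), we take $m$ distinct conjugates with $0\leq j_i<m$. If the residue degree of $t$ is at least $m$, the points $\sigma^jt$ will do. Otherwise every conjugate has this form.
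\end{enumerate}

We place these tuples in an affinoid $Y$ over $\C_p$. It carries maps $t_i\colon Y\to\widehat U^{\rm rig}$, a vector bundle $E$ of rank at most $r$, and maps $\alpha_i\colon E\to t_i^*H_{\chi_{j_i}}$. Away from the cusps, $E$ has a flat connection and the $\alpha_i$ are horizontal and injective on fibres.

Suppose first that we are in (a), or that no $t$ reduces to a cusp. Then
\begin{gather*}z(t_i)=z(t)^{p^{j_i}}(1+w_i),\qquad|w_i|\leq s,\end{gather*}
for a fixed $s<1$. (In (a) we use that $|z(t)|\to1$.) Let $Y$ be the product of $\widehat U^{\rm rig}$ with the discs $|w_i|\leq s$, and let $E$ be the pull back of $H_\chi$ from the first factor. Let $\alpha_i$ be the inverse of the $j_i$-th iterate of $\Phi$, followed by parallel transport from $\varphi^{j_i}t$ to $t_i$.

In the remaining situation all $t$ reduce to one cusp $x$, and $\rho(t)\leq s$ for a fixed $s<1$. Let $Y=\prod_iD([\sigma^{j_i}x],s)$, and let $E$ be the constant bundle on the space of horizontal sections of $H_\chi$ over $D_x$. The $j_i$-th iterate of $\Phi\varphi^*$ identifies the horizontal sections of $H_{\chi_{j_i}}$ over $D_{\sigma^{j_i}x}$ with this space. Let $\alpha_i$ be the inverse identification, followed by evaluation at $t_i$.

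Let $Y'\subset Y$ be the locus where the map $E\to\bigoplus_it_i^*(H_{\chi_{j_i}}/F^k)$ is not injective on fibres. It is defined by the vanishing of minors, and by \eqref{eqnGamma} it contains all our tuples. Affinoid algebras are noetherian, so one irreducible component of $Y'$ contains infinitely many of the tuples. A point of $S(\overline\Q_p)$ has finitely many conjugates, so each $t_i$ is nonconstant on this component. In (a) and (c) the $t_i$ are also pairwise distinct on it.

Choose a general formal arc through a general smooth point of this component, and identify $\C_p$ with $\C$. We obtain nonconstant arcs $t_i\in S(\C[[\xi]])$, and a nonzero section $v$ of $E$ along the arc with $\alpha_i(v)\in F^k$ for all $i$. After a horizontal trivialization of $E$ we can apply Proposition~\ref{prpAS} to any set of pairwise unlinked arcs.

In (b) no two arcs are linked, and we contradict \eqref{eqnCrit}. In (a) and (c) we have $Br$ distinct arcs for the same piece. Among them are $r$ pairwise unlinked ones, and $r(a(\chi)-2)\geq r$ is again a contradiction.\qed

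\section{Case of monomial deformations}\label{secMon}

We return to the pencil $X_\lambda$, with $K=\Q$ and $G=G_{\max}$. Throughout, at most one $b_i$ is zero, $d$ is large in terms of $n$, and implied constants depend only on $n$.

A character $\chi$ of $G$ is a coset $\{\mm+s\bb\colon s\in\F_d\}$ of vectors in $\F_d^{n+1}$ with coordinate sum zero. Call $s$ \emph{good} if $\mm+s\bb$ has no zero entry, and \emph{bad} otherwise. For a vector $\mm$ of positive integers with sum $ld$, put
\begin{gather*}\omega_\mm=\frac{\prod x_i^{m_i-1}}{\big(\sum x_i^d+\lambda\prod x_i^{b_i}\big)^l}\sum_{i=0}^n(-1)^ix_i\,dx_0\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_n .\end{gather*}
At $\lambda=0$, the residues of the forms with $0<m_i<d$ are a basis of the primitive cohomology, and the residue of $\omega_\mm$ has Hodge type $(n-l,l-1)$, see \cite{Shioda,Kl17}. So the rank $r$ of $H_\chi$ is the number of good $s$.

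If some $b_i$ is zero, then $H_0=0$. If $H_\chi\neq0$, then the bad values are the $-m_i/b_i$ with $b_i\neq0$. There are between $1$ and $n+1$ of them. If there is only one, then some vector in the coset has at least $n$ zero entries, so $\chi=0$.

\begin{Lemma}\label{lemHodge}
If $H_\chi\neq0$, then $\sum_{u\in\F_d^*}a(u\chi)\gg d^2/(\log d)^2$.
\end{Lemma}

\begin{proof}
Call a vector \emph{paired} if its indices can be partitioned into pairs on each of which the entries add up to zero in $\F_d$. The vector $\bb$ is not paired, since that would force two zero entries. So each partition works for at most one of the vectors $\mm+s\bb$. Hence there are at least $d-n-1-n!$ good $s$ for which $\mm+s\bb$ is not paired. By Lemma~\ref{lemApp}, each of them contributes $\gg d/(\log d)^2$ to the sum.
\end{proof}

The description of the pieces by hypergeometric equations is well known, see \cite{Kl07,KaDw}. We derive the form that we need. Put $z=(-\lambda/d)^d\prod_{b_i\neq0}b_i^{b_i}$.

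\begin{Lemma}\label{lemHyp}
Let $H_\chi\neq0$. The dual of $H_\chi$ is the pull back of an irreducible local system $\LL$ on the $z$-line minus $\{0,1,\infty\}$. The local monodromy of $\LL$ at $0$ has eigenvalues $e^{2\pi is/d}$ with $s$ good. The piece $H_\chi$ is irreducible, and its monodromy is finite or big.
\end{Lemma}

\begin{proof}
Choose a representative $\mm$ with $0<m_i<d$. At $\lambda=0$, Griffiths--Dwork reduction shows that the class of $\Gamma(l)\,\omega_{\mm'}/\prod\Gamma(m'_i/d)$, where $ld=\sum m_i'$, depends only on $\mm'$ modulo $d$. It vanishes if $d$ divides some $m'_i$. Expanding $\omega_\mm$ in powers of $\lambda$, we see that its periods span the same space as the $r$ independent series
\begin{gather*}y_s=\sum_{j\equiv s\bmod d}\frac{(-\lambda)^j}{j!}\prod_{i=0}^n\Gamma\Big(\frac{m_i+jb_i}{d}\Big),\qquad s\text{ good}.\end{gather*}
So this space is the dual of $H_\chi$. With $\theta=z\,d/dz$, the series are killed by
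\begin{gather*}\prod_{s=0}^{d-1}\Big(\theta-\frac sd\Big)-z\prod_{i=0}^n\prod_{c=0}^{b_i-1}\Big(\theta+\frac{m_i+cd}{b_id}\Big).\end{gather*}
Their span is stable under the loop around $z=0$ and under all loops in the $\lambda$-line. So it is a local subsystem $\LL$ of the solutions of this operator.

The local monodromy at $z=1$ is a pseudo-reflection, so at most one irreducible constituent of $\LL$ is ramified there. Any other constituent has the monodromy of $z^{s/d}$ with $s$ good. Comparing exponents at infinity then gives $m_i+sb_i\equiv0\bmod d$ for some $i$, which is impossible. Hence $\LL$ is irreducible, and it is hypergeometric by Levelt's theorem.

The eigenvalues at $0$ form a proper nonempty subset of $\mu_d$, and $d$ is prime. So they are not stable under multiplication by any root of unity other than $1$. Hence $\LL$ is not induced from a Kummer cover, and by Clifford's theorem its pull back to the $\lambda$-line is irreducible. By the theorem of Beukers and Heckman \cite{BH}, in the form of \cite[Theorem~3.5.8]{KaES}, an irreducible hypergeometric local system which is not Kummer induced is either induced from rank one, or its connected monodromy group has derived group $1$, $\mathrm{SL}_r$, $\mathrm{SO}_r$ or $\mathrm{Sp}_r$. Our connected monodromy group is semisimple, because $H_\chi$ comes from geometry. The last assertion follows.
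\end{proof}

\begin{Lemma}\label{lemComm}
Suppose that $\chi\neq0$ and that $H_\chi$ has big monodromy. Then $H_{u\chi}$ is commensurable with $H_\chi$ for at most $6\cdot42^2n(n+1)$ values of $u\in\F_d^*$.
\end{Lemma}

\begin{proof}
We first show that, for $\LL$, a nonconstant point is linked to at most $42$ points. By Lemma~\ref{lemLinks} the number $e$ of such points is finite. The symmetric functions of the points linked to $z$ define a map $\pi\colon\PP^1\to C\cong\PP^1$ of degree $e$, whose general fibres are the classes of linked points. The isomorphisms along links are unique, so they satisfy the cocycle condition. Hence $\g(\LL)$ descends to a dense open subset of $C$.

Let $o_y\leq\infty$ be the order of its local monodromy at $y\in C$. At every point above $y$ other than $0,1,\infty$, the ramification index of $\pi$ is divisible by $o_y$. The Riemann--Hurwitz formula gives $2e-2\geq\sum_y(e-e/o_y)-3$, that is,
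\begin{gather*}e\Big(\sum_y\big(1-1/o_y\big)-2\Big)\leq1 .\end{gather*}
The monodromy is not virtually solvable, so the orbifold $(C,(o_y))$ is hyperbolic. The bracket is therefore at least $1/42$, and $e\leq42$.

Choose $\iota_u\in\Aut(\C)$ acting on $\mu_d$ by the $u$-th power. The local systems $\iota_u\LL$ pull back to the duals of the conjugates of $H_\chi$. Suppose that $Z$ is a link between $\LL$ and $\iota_u\LL$. By the previous paragraph, both projections of $Z$ have degree at most $42$. Take a point of the complete normalization of $Z$ which lies above $0$ in the first factor. Let $y$ be its image in the second factor, and let $e_1,e_2\leq42$ be the two ramification indices.

Write $h_y$ for the local monodromy of $\LL$ at $y$. An isomorphism of Lie algebras carries $\Ad(h_0)^{e_1}$ to $\Ad(\iota_uh_y)^{e_2}$. Since $\Ad(h_0)$ has prime order $d>42$, we have $y\in\{0,1,\infty\}$. So there are at most $3\cdot42^2$ possible triples $(y,e_1,e_2)$.

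For $r>8$, every isomorphism between our classical Lie algebras comes from an isomorphism of the standard representations, possibly after dualizing. So if $u$ and $u'$ give the same triple, then $\iota_u^{-1}h_0^{e_1}$ and $\iota_{u'}^{-1}h_0^{e_1}$ have the same eigenvalues, up to a scalar and up to inversion. Hence an affine map of $\F_d$ with slope $\pm u/u'$ preserves the set of bad $s$. This set has between $2$ and $n+1$ elements, so at most $n(n+1)$ affine maps preserve it. Thus each triple occurs for at most $2n(n+1)$ values of $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMon}]
Let $\chi\neq0$ and $H_\chi\neq0$. We show that $\Sigma_p(\chi)$ is finite.

Suppose that the monodromy is finite. Each conjugate is irreducible, so it has a single Hodge type. By Lemma~\ref{lemHodge} some conjugate then has $F^k=0$. By Remark~\ref{rmkEmpty}, $\Sigma_p(\chi)$ is empty.

Otherwise the monodromy is big. In each commensurability class of conjugates choose a member for which $a$ is maximal, and let $I$ be the resulting set. Lemmas~\ref{lemHodge} and~\ref{lemComm} give $\sum_{\chi'\in I}a(\chi')\gg d^2/(\log d)^2$, whereas $2|I|+r\leq3d$. So \eqref{eqnCrit} holds for $d\geq d_0(n)$, and Theorem~\ref{thmGen} applies.

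This proves (1). If some $b_i$ is zero then $H_0=0$, which gives the first assertion of (2). A nonzero primitive algebraic class on $X_\lambda$ with $\lambda$ transcendental would specialize to such a class on every smooth member. This gives the last assertion.
\end{proof}

\begin{Remark}\label{rmkInv}
Suppose that all $b_i$ are positive. Then $H_0$ has rank $d-1$, and it is the piece responsible for the common factor in \cite{Kl17}. Lemma~\ref{lemHodge} gives $a(0)\geq3$. By Hodge symmetry $H_0$ has more than one Hodge type, so its monodromy is big. By Theorem~\ref{thmGen}(2), all but finitely many $\lambda$ for which $H_0$ contains a nonzero Tate class have bounded local degrees above $p$. Together with Theorem~\ref{thmMon}, this shows that $X_\lambda$ has a nonzero primitive algebraic class for only finitely many roots of unity $\lambda$.
\end{Remark}

\section{Case of Lefschetz pencils}\label{secLef}

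\begin{proof}[Proof of Theorem~\ref{thmCyc}]
Let $K$ be generated by the coefficients of $f_0$ and $f_1$, and let $G=\mu_d$ act on $x_3$. The nonzero pieces are $H_1,\dots,H_{d-1}$, and they are conjugate. Griffiths' description of the cohomology gives
\begin{gather*}r=\rk H_e=d^2-3d+3,\qquad h^{2,0}(H_e)=\binom{d-e-1}2,\qquad a(e)=h^{0,2}(H_e)=\binom{e-1}2 .\end{gather*}

Carlson and Toledo \cite[Sections~5--7]{CaTo} showed that the monodromy of the universal family of these covers on $H_e$ is an irreducible group generated by complex reflections, and that such a group is finite or projectively Zariski dense in the unitary group. It is not finite, since $H_e$ has more than one Hodge type. The fundamental group of the smooth locus of a Lefschetz pencil surjects onto that of the space of smooth plane curves. So the connected monodromy group of our pencil on $H_e$ is $\mathrm{SL}_r$.

By Lemma~\ref{lemUnique}, commensurable pieces have the same Hodge numbers up to a shift and a reversal. Take $I=\{d-1,d-2,d-3,d-4\}$. The corresponding pairs $(h^{2,0},h^{0,2})$ are
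\begin{gather*}\Big(0,\binom{d-2}2\Big),\qquad\Big(0,\binom{d-3}2\Big),\qquad\Big(1,\binom{d-4}2\Big),\qquad\Big(3,\binom{d-5}2\Big).\end{gather*}
The first two pieces have two Hodge types. Their Hodge numbers are different, and they are not reverses of each other because $\binom{d-2}2+\binom{d-3}2=(d-3)^2\neq r$. The last two pieces have three Hodge types, and their smallest Hodge numbers differ. So no two of the four are commensurable.

Condition \eqref{eqnCrit} reads $(d-3)^2+(d-5)^2-8\geq d^2-3d+3$. This is equivalent to $d^2-13d+23\geq0$, which holds for $d\geq11$. By Theorem~\ref{thmGen} the Picard number is one for all but finitely many $t\in\overline K$. By specialization it is also one for all $t$ transcendental over $K$. Finally, the Picard group is torsion free and the hyperplane class has prime self-intersection, so this class is a generator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmLoc}]
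Take $G$ trivial. By \cite[Section~4.4]{De80}, the monodromy on the primitive cohomology is finite or Zariski dense in the orthogonal group. It is irreducible and there are several Hodge types, so it is not finite. Since $a(0)=p_g\geq4$, Theorem~\ref{thmGen}(2) applies. The last assertion holds because only finitely many roots of unity have degree less than $m$ over $\Q_p$.
\end{proof}

\appendix

\section{Hodge types of Fermat characters}\label{appFer}

In prime degree, a Fermat character all of whose conjugates have middle Hodge type is paired, see \cite{Shioda}. The usual proof rests on the nonvanishing of $L(1,\psi)$ for odd characters $\psi$. We need a quantitative version. Write $\langle\cdot\rangle$ for the fractional part.

\begin{Lemma}\label{lemApp}
Let $d$ be a prime which is large in terms of $n$, and suppose that $\mm\in(\F_d^*)^{n+1}$ is not paired. Then the number of $u\in\F_d^*$ with $\sum_i\langle um_i/d\rangle>(n+1)/2$ is $\gg d/(\log d)^2$.
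\end{Lemma}

\begin{proof}
Put $\beta(u)=\sum_i\big(\langle um_i/d\rangle-\frac12\big)$. This function is odd and bounded by $n+1$. So it suffices to prove that $\sum_u\beta(u)^2\gg d/(\log d)^2$. For an odd character $\psi$ of $\F_d^*$ we have
\begin{gather*}\Big|\sum_u\beta(u)\psi(u)\Big|=\frac{\sqrt d}{\pi}\,|L(1,\psi)|\,\Big|\sum_i\psi(m_i)\Big| .\end{gather*}
Let $N_x$ be the number of $i$ with $m_i=x$. Since $\mm$ is not paired, orthogonality gives
\begin{gather*}\sum_{\psi\text{ odd}}\Big|\sum_i\psi(m_i)\Big|^2=\frac{d-1}2\sum_{x\in\F_d^*/\pm1}(N_x-N_{-x})^2\geq\frac{d-1}2 .\end{gather*}
The quadratic character contributes at most $(n+1)^2$ to this sum. For the other odd characters we have $|L(1,\psi)|\gg1/\log d$ by \cite[Theorem~11.4]{MV}. Parseval's identity now gives $(d-1)\sum_u\beta(u)^2\gg d^2/(\log d)^2$.
\end{proof}

\end{document}
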